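\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\tX}{\widetilde X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Hy}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\delta}
\newcommand{\Vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Exponential mixing and volume growth for hyperbolic buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow on a compact quotient of a hyperbolic building is exponentially mixing, for the Bowen--Margulis measure and for every H\"older equilibrium state. It follows that the volume of balls has an asymptotic formula with a power saving. Among geodesically complete, piecewise hyperbolic, locally CAT($-1$) complexes of dimension two, exponential mixing holds exactly when all links have diameter $\pi$.
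\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, connected, locally CAT($-1$) space, with universal cover $\tX$ and fundamental group $\G$. Its \emph{volume entropy} is
\[ h=\lim_{R\to\infty}\frac1R\ln\#\{\g\in\G : d(p,\g p)\le R\}. \]
This is the topological entropy of the geodesic flow, and it is attained by a unique invariant probability, the Bowen--Margulis measure. When that measure is mixing, the number of orbit points is asymptotic to a multiple of $e^{hR}$ (Margulis for manifolds, Roblin \cite{Ro} in general). The error in this formula is governed by the speed of mixing.

For negatively curved manifolds, exponential mixing is known from the work of Dolgopyat \cite{Dol}, Liverani \cite{Liv}, Giulietti, Liverani and Pollicott \cite{GLP}, and Stoyanov \cite{Sto}. These proofs use the smoothness of the flow. Much less is known for singular spaces. On a metric graph the flow is a suspension with a locally constant roof, and such flows do not mix exponentially (\cite{Ru}, \cite{Pol}). Broise-Alamichel, Parkkonen and Paulin \cite{BPP} developed counting in CAT($-1$) spaces, with error terms for manifolds and for trees. Constantine, Lafont and Thompson \cite{CLT} coded the flow by a subshift of finite type. To our knowledge, no branching space of dimension at least two was known to mix exponentially.

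Hyperbolic buildings are the most regular spaces of this kind. Ledrappier and Lim \cite{LL} expressed their volume entropy as the pressure of a discontinuous function on an apartment, and proved that their Bowen--Margulis measure does not project to the Liouville measure. So this measure cannot be studied through the symmetries of an apartment, nor as a H\"older equilibrium state of a smooth flow.

We show that it is exponentially mixing nonetheless. The regularity that smoothness would provide comes from the Ptolemy inequality at infinity, which holds in every CAT($-1$) space. The non-integrability comes from the fact that this inequality is an equality on the boundary of a hyperbolic plane.

\subsection{Statements of results}
Let $\cG(X)$ be the space of bi-infinite geodesics of $X$, and $\phi_t$ the geodesic flow. An invariant probability $m$ is \emph{exponentially mixing} if for each $\alpha\in(0,1]$ there are $C,\e>0$ such that
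\[ \Big|\int F\cdot G\circ\phi_t\,dm-\int F\,dm\int G\,dm\Big|\le Ce^{-\e t}\|F\|_{C^\alpha}\|G\|_{C^\alpha} \]
for all $\alpha$-H\"older functions $F,G$ and all $t\ge0$. Our hypothesis is a form of positive hyperbolic rank:
\begin{itemize}
\item[(H)] \emph{Every geodesic segment of $\tX$ lies in an isometrically embedded copy of the plane $\Hy^2$ of curvature $-1$.}
\end{itemize}
It holds for hyperbolic buildings of every dimension $n\ge2$, regular or not.

\begin{theo}\label{th:mixing}
Let $X$ be a compact locally CAT$(-1)$ space satisfying {\rm(H)}, for instance the quotient of a hyperbolic building by a torsion-free uniform lattice. Then the equilibrium state of every H\"older function on $\cG(X)$ is exponentially mixing. In particular, so is the Bowen--Margulis measure.
\end{theo}

Let $(\mu_p)_{p\in\tX}$ be the Patterson--Sullivan density, and let $\|m\|$ be the total mass of the associated Bowen--Margulis measure.

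\begin{cor}\label{cor:volume}
Under {\rm(H)} there is $\e>0$ such that, uniformly in $p,q\in\tX$,
\[ \#\{\g\in\G: d(p,\g q)\le R\}=\frac{\|\mu_p\|\,\|\mu_q\|}{h\,\|m\|}\,e^{hR}+O(e^{(h-\e)R}). \]
Hence, in a hyperbolic building with a torsion-free uniform lattice,
\[ \Vol B(p,R)=c(p)\,e^{hR}+O(e^{(h-\e)R}),\qquad c(p)>0. \]
\end{cor}

In dimension two we have a converse. A link of diameter $\pi$ is a one-dimensional spherical building (see \cite{BB}), so the next result says that exponential mixing detects the local structure of a building.

\begin{theo}\label{th:dim2}
Let $X$ be a finite connected two-dimensional complex whose faces are convex hyperbolic polygons. Assume that $X$ is locally CAT$(-1)$ and geodesically complete. Then the Bowen--Margulis measure is exponentially mixing if, and only if, the link of every vertex has diameter $\pi$.
\end{theo}

For example, a hyperbolic surface with a cone point of angle greater than $2\pi$ is not exponentially mixing. Our rates are not explicit, and we do not obtain a converse in higher dimensions. We also leave open the question, raised in \cite{LL}, of the metric of minimal volume entropy on a building.

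The proof of Theorem \ref{th:mixing} amounts to a power decay for one oscillatory integral on the boundary, that is, a fractal uncertainty principle. We prove it by the induction on scales of Dyatlov and Jin \cite{DJ}, who treated smooth phases on the line. The passage from such an estimate to transfer operators is in the spirit of \cite{DZ}, and the passage from transfer operators to mixing follows \cite{Pol} and \cite{Dol}. What is new is that the argument needs no differentiable structure.

Section \ref{s:prelim} collects the background. In Section \ref{s:mixing} we prove Theorem \ref{th:mixing}. In Section \ref{s:appl} we prove Corollary \ref{cor:volume} and Theorem \ref{th:dim2}.

\section{Preliminaries}\label{s:prelim}

\subsection{Buildings}
A hyperbolic building of dimension $n\ge2$ is a CAT($-1$) polyhedral complex covered by apartments. These are convex subsets isometric to $\Hy^n$, and any two points lie in one of them. So (H) holds. Since $\tX$ is proper, (H) and the Arzel\`a--Ascoli theorem imply that every complete geodesic also lies in a hyperbolic plane.

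We write $\cG(X)=\G\backslash\cG(\tX)$, with the quotient of the metric
\[ d_\cG(v,w)=\frac12\int_{\mathbb R} d(v(t),w(t))\,e^{-|t|}\,dt. \]
The map $\phi_t$ is $e^{|t|}$-Lipschitz. Other exponential weights give the same H\"older functions.

\subsection{The boundary and the Bowen--Margulis measure}
Let $(\cdot|\cdot)_p$ be the Gromov product, which extends continuously to $\tX\cup\partial\tX$, and put $d_p(\xi,\eta)=e^{-(\xi|\eta)_p}$. The Busemann function is
\[ \beta_\eta(p,q)=\lim_{z\to\eta}\big(d(p,z)-d(q,z)\big)=d(p,q)-2(p|\eta)_q. \]
The function $d_p\le1$ satisfies the triangle inequality on $\tX\cup\partial\tX$ \cite{NS}, and is a metric on $\partial\tX$. There it satisfies the \emph{Ptolemy inequality} \cite{FS}:
\begin{equation}\label{eq:ptolemy}
\big|d_p(\xi,\eta)\,d_p(\xi',\eta')-d_p(\xi,\eta')\,d_p(\xi',\eta)\big|\le d_p(\xi,\xi')\,d_p(\eta,\eta').
\end{equation}
Changing $p$ multiplies the three products by the same factor. If $p$ lies in a hyperbolic plane, $d_p$ is half the chordal metric on its boundary circle. By Ptolemy's theorem, \eqref{eq:ptolemy} is therefore an equality, for every $p$, when the four points lie on such a circle and the pairs $\{\xi,\xi'\}$, $\{\eta,\eta'\}$ lie on disjoint arcs.

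Suppose that $\partial\tX$ is infinite. The Patterson--Sullivan density is an equivariant family of finite measures of full support, with $d\mu_p/d\mu_q(\eta)=e^{-h\beta_\eta(p,q)}$. In the coordinates given by the endpoints $\xi=v(-\infty)$, $\eta=v(+\infty)$ and the time $s$,
\[ dm=d_p(\xi,\eta)^{-2h}\,d\mu_p(\xi)\,d\mu_p(\eta)\,ds. \]
This measure descends to $\cG(X)$, and $m/\|m\|$ is the unique measure of maximal entropy (\cite{Ro}, \cite{Ric}). A ball of radius $R$ contains $O(e^{hR})$ orbit points \cite{Coo}.

\subsection{Coding of geodesics}
We use the following result.

\begin{theo}[\cite{CLT}]\label{th:CLT}
Let $X$ be compact and locally CAT$(-1)$, with $\partial\tX$ infinite. There are an irreducible subshift of finite type $(\Sigma,\sigma)$, a H\"older function $r>0$ and a H\"older map $\pi:\Sigma\to\cG(X)$ with $\pi(\sigma\omega)=\phi_{r(\omega)}\pi(\omega)$, such that the induced map from the suspension of $\Sigma$ under $r$ to $\cG(X)$ is onto and finite-to-one.
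\end{theo}

We make three standard reductions (see \cite{PP}). Passing to a power of $\sigma$ on a cyclic component, we assume that $\Sigma$ is mixing. Replacing $r$ by a cohomologous positive function, and sliding $\pi$ along the flow accordingly, we assume that $r(\omega)$ depends only on $(\omega_n)_{n\ge0}$. Passing to long blocks, we assume that on each cylinder $\{\omega_0=a\}$ the oscillations of $\pi$ and $r$ are as small as we wish.

On each such cylinder choose a lift $\tilde\pi$ of $\pi$ to $\cG(\tX)$, with image of small diameter. Write $r_n$, $n\in\mathbb Z$, for the Birkhoff sums of $r$. As $\G$ acts freely and cocompactly,
\begin{equation}\label{eq:lift}
\phi_{r_n(\omega)}\tilde\pi(\omega)=\g_n(\omega)\,\tilde\pi(\sigma^n\omega),
\end{equation}
where $\g_n(\omega)\in\G$ depends only on the symbols from $\omega_0$ to $\omega_n$. Fix $o\in\tX$. The points $\tilde\pi(\omega)(0)$ stay in a bounded set. Hence $\g_no$ is at bounded distance from $\tilde\pi(\omega)(r_n)$, and $d(o,\g_no)=|r_n|+O(1)$.

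Let $\Sigma^+_a$ and $\Sigma^-_a$ be the sets of futures $x=(x_n)_{n\ge0}$ and of pasts $y=(y_n)_{n\le0}$ whose zeroth symbol is $a$, and let $\Sigma^+=\bigcup_a\Sigma_a^+$. By \eqref{eq:lift}, the endpoints of $\tilde\pi(\omega)$ are H\"older functions
\[ \xi(y)=\lim_{n\to\infty}\g_{-n}o,\qquad \eta(x)=\lim_{n\to\infty}\g_no \]
of the past and of the future of $\omega$. There is $\dd_0>0$ with $d_o(\xi(y),\eta(x))\ge\dd_0$ on every $\Sigma_a^-\times\Sigma_a^+$. On this product we put
\[ \Phi(y,x)=2\ln d_o(\xi(y),\eta(x)),\qquad y^nx=(y_{-n},\dots,y_{-1},x_0,x_1,\dots). \]

\subsection{Transfer operators}\label{ss:transfer}
The facts in this subsection are in \cite{PP}. Since the coding is onto and finite-to-one, the equilibrium state of a H\"older function on $\cG(X)$ is the image of $\hat\nu=\nu\times dt/\bar r$. Here $\nu$ is a Gibbs measure on $\Sigma$ and $\bar r=\int r\,d\nu$. Its marginal $\nu^+$ on $\Sigma^+$ is preserved by a normalized operator
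\[ \cL f(x)=\sum_{\sigma x'=x}e^{\varphi(x')}f(x'),\qquad\cL1=1, \]
with $\varphi$ H\"older. Put $\cL_sf=\cL(e^{-sr}f)$ and $b=\operatorname{Im}s$.

Let $d_\theta(x,x')=\theta^n$ when the first disagreement is at place $n$, and take $\theta<1$ close enough to $1$ for $r$ and $\varphi$ to be Lipschitz. Let $|f|_\theta$ be the largest of the Lipschitz constants of $f$ on the sets $\Sigma_a^+$. Put
\[ \|f\|_\theta=\|f\|_\infty+|f|_\theta,\qquad \|f\|_{(b)}=\|f\|_\infty+|f|_\theta/|b|. \]
There are $C$ and $\rho<1$ such that, for $|\re s|\le1\le|b|$,
\begin{gather}
\Big\|\cL^nf-\int f\,d\nu^+\Big\|_\infty\le C\rho^n\|f\|_\theta,\label{eq:RPF}\\
\|\cL_s^nf\|_{(b)}\le Ce^{n|\re s|\max r}\big(\|f\|_\infty+\theta^n\|f\|_{(b)}\big).\label{eq:LY}
\end{gather}

Fix a point $x^a\in\Sigma^+_a$. Let $\nu^-$ be the probability on $\Sigma_a^-$ giving mass $e^{\varphi_n(y^nx^a)}$ to the cylinder $[y_{-n}\dots y_0]$, where $\varphi_n$ is the Birkhoff sum. The function $K(y,x)=\exp\sum_{n\ge1}\big(\varphi(y^nx)-\varphi(y^nx^a)\big)$ is H\"older, and
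\begin{equation}\label{eq:kernel}
\cL_s^nf(x)=\int e^{-sr_n(y^nx)}f(y^nx)\,K(y,x)\,d\nu^-(y)\qquad(x\in\Sigma^+_a).
\end{equation}
For both $\nu^+$ and $\nu^-$, adding one symbol to a cylinder multiplies its measure by a factor which is bounded below.

\section{Exponential mixing}\label{s:mixing}

In this section $X$ satisfies (H).

\subsection{Cross-ratios on cylinders}
The first lemma identifies the phase in \eqref{eq:kernel}.

\begin{lem}\label{lem:phase}
There is a continuous function $u$ on $\Sigma^+$ such that, for $y\in\Sigma^-_a$ and $x,x'\in\Sigma^+_a$,
\[ r_n(y^nx)-r_n(y^nx')=\Phi(y,x)-\Phi(y,x')+u(x)-u(x')+O(\theta^n). \]
\end{lem}

\begin{proof}
If $\omega$ and $\omega'$ have the same future $x$, then by \eqref{eq:lift} the points $\tilde\pi(\omega)(r_n)$ and $\tilde\pi(\omega')(r_n)$ approach each other. So $u(x)=\beta_{\eta(x)}(o,\tilde\pi(\omega)(0))$ depends only on $x$. By \eqref{eq:lift} and the cocycle identity for $\beta$,
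\[ r_n(y^nx)=-u(y^nx)+\beta_{\eta(x)}(\g_{-n}(y)o,o)+u(x). \]
The middle term is $d(o,\g_{-n}(y)o)-2(\g_{-n}(y)o\,|\,\eta(x))_o$. Subtract the same formula for $x'$ and let $n\to\infty$. As $u(y^nx)-u(y^nx')\to0$, the limit is the one stated. The convergence has rate $\theta^n$ because $r$ is Lipschitz.
\end{proof}

Fix a symbol $a$ and a number $L\ge4$. For $k\ge1$, let $\cJ_k$ be the partition of $\Sigma^+_a$ into the cylinders $[x_0\dots x_n]$ for which $n$ is the first index with $d(o,\g_no)\ge k\ln L$. Define the partition $\cI_k$ of $\Sigma^-_a$ in the same way with $\g_{-n}$. These partitions are nested. We call the elements of level $k+1$ inside an element of level $k$ its \emph{children}. A child has at most $O(\ln L)$ more symbols than its parent, so its relative measure is at least some $\lambda=\lambda(L)>0$.

Put $|x-x'|=d_o(\eta(x),\eta(x'))$ and
\[ D(y,y';x,x')=\Phi(y,x)-\Phi(y',x)-\Phi(y,x')+\Phi(y',x'). \]
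The next lemma is the only place in this section where (H) is used.

\begin{lem}\label{lem:cross}
There are $C_0,c_0>0$, independent of $L$, such that for all $I\in\cI_k$ and $J\in\cJ_\ell$:
\begin{enumerate}
\item $|x-x'|\le C_0L^{-\ell}$ for $x,x'\in J$;
\item $|D(y,y';x,x')|\le C_0L^{-k}|x-x'|$ for $y,y'\in I$ and $x,x'\in\Sigma_a^+$;
\item $|D(y,y';x,x')|\ge c_0L^{-k-\ell}$ for some $y,y'\in I$ and $x,x'\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=[x_0\dots x_n]$ and $\g=\g_n$, so that $d(o,\g o)=\ell\ln L+O(1)$. The geodesics with future in $J$ pass near $o$ and later near $\g o$. Hence $\eta(J)$ has diameter $O(L^{-\ell})$, which is (1). Likewise $\xi(I)$ has diameter $O(L^{-k})$. The two products on the left of \eqref{eq:ptolemy} are at least $\dd_0^2$, and $D$ is twice the logarithm of their ratio. This gives (2).

For (3), we first show that $\eta(J)$ contains a ball of radius $cL^{-\ell}$. The coding is onto, so the $\G$-translates of the compact sets $\eta(\Sigma^+_{a'})$ cover $\partial\tX$. By Baire's theorem, one of these sets has nonempty interior. By irreducibility each of them contains a translate of every other, so they all contain a ball of some fixed radius. Now $\eta(J)=\g\,\eta(\Sigma^+_{x_n})$, and $\g^{-1}$ is $e^{d(o,\g o)}$-Lipschitz for $d_o$. This proves the claim. In the same way, $\xi(I)$ contains a ball of radius $cL^{-k}$. We may take $c\le\dd_0/2$.

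Let $\xi_0$ and $\eta_0$ be the centers of the two balls. By (H), they lie on the boundary circle of a hyperbolic plane. Follow this circle from $\xi_0$ to the first point $\xi_1$ at distance $cL^{-k}/2$, and from $\eta_0$ to the first point $\eta_1$ at distance $cL^{-\ell}/2$. The two arcs are disjoint, so \eqref{eq:ptolemy} is an equality for $\xi_0,\xi_1,\eta_0,\eta_1$. Since $|\ln t-\ln t'|\ge|t-t'|$ on $(0,1]$, preimages of these points in $I$ and $J$ satisfy (3) with $c_0=c^2/2$.
\end{proof}

The following uncertainty principle is proved in Section \ref{ss:fup}.

\begin{prop}\label{prop:fup}
Let $A$ range over a bounded set of H\"older functions on $\Sigma^-_a\times\Sigma^+_a$. There are $C>0$ and $\e\in(0,1)$ such that, for all bounded measurable $F$ and all $|b|\ge1$,
\[ \int_{\Sigma^+_a}\Big|\int_{\Sigma_a^-}e^{-ib\Phi(y,x)}A(y,x)F(y)\,d\nu^-(y)\Big|\,d\nu^+(x)\le C|b|^{-\e}\|F\|_\infty. \]
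\end{prop}

\subsection{Proof of Theorem \ref{th:mixing}}
We take Proposition \ref{prop:fup} for granted and begin with the resolvent, acting on $d_\theta$-Lipschitz functions.

\begin{prop}\label{prop:resolvent}
There is $\e_0>0$ such that $(1-\cL_s)^{-1}$ is holomorphic for $\re s\ge-\e_0$, except for a simple pole at $0$ with residue $f\mapsto\bar r^{-1}\int f\,d\nu^+$. For $|\re s|\le\e_0$ and $|b|$ large, $\|(1-\cL_s)^{-1}\|_{(b)}\le|b|$.
\end{prop}

\begin{proof}
Choose $B$ such that $n=\lceil B\ln|b|\rceil$ satisfies $\theta^n,\rho^n\le|b|^{-2}$, and put $E=e^{n|\re s|\max r}$. Let $\|f\|_{(b)}\le1$ and $f_j=\cL_s^{jn}f$.

In \eqref{eq:kernel}, replace $f(y^nx)$ by $f(y^nx^a)$, and apply Lemma \ref{lem:phase} with $x'=x^a$. Both steps make an error $O(E|b|\theta^n)$. We get
\[ f_1(x)=e^{-s(u(x)-u(x^a))}\int e^{-ib\Phi(y,x)}A(y,x)F(y)\,d\nu^-(y)+O(E/|b|), \]
where
\[ A=e^{-(\re s)\Phi}K,\qquad F(y)=e^{s\Phi(y,x^a)-sr_n(y^nx^a)}f(y^nx^a)=O(E). \]
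By Proposition \ref{prop:fup}, $\int|f_1|\,d\nu^+\le CE|b|^{-\e}$. By \eqref{eq:LY}, $\|f_j\|_{(b)}\le CE^j$ for $j=1,2$. Since $|f_2|\le E\,\cL^n|f_1|$, \eqref{eq:RPF} gives $\|f_2\|_\infty\le CE^2|b|^{-\e}$. Then \eqref{eq:LY} gives $\|f_3\|_{(b)}\le CE^3|b|^{-\e}$.

If $\e_0$ is small, then $E^3\le C|b|^{\e/2}$. So $\|\cL_s^{3n}\|_{(b)}\le1/2$ for $|b|$ large, and $\sum_{k\ge0}\|\cL_s^k\|_{(b)}\le CnE^3\le|b|$.

It remains to treat bounded $b$. Suppose that $\cL_{ib}$ has spectral radius $1$ for some $b\ne0$. By \cite[Theorem 4.5]{PP}, $e^{-ibr}=z\,(w\circ\sigma)/w$ for a constant $z$ and a Lipschitz function $w$, both of modulus one. Then $\cL_{ikb}w^k=z^kw^k$ for all $k\ge1$, which contradicts the estimate just proved. Near $s=0$, the operator $\cL_s$ has a simple eigenvalue $1-\bar rs+O(s^2)$, and the rest of its spectrum lies in a disc of radius less than $1$. For $\re s>0$ its spectral radius is less than $1$. Decreasing $\e_0$, we conclude by compactness.
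\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mixing}]
Let $F,G$ have $C^\alpha$ norm at most $1$, and let $\mathcal C(t)$ be their correlation, without subtracting the means. Take $\theta$ so close to $1$ that $d_\cG(\pi\omega,\pi\omega')^\alpha\le Cd_\theta(\omega,\omega')$ for the two-sided metric $d_\theta$.

Extend each $x\in\Sigma_a^+$ to $\bar x\in\Sigma$ by a fixed past depending only on $a$. For $T>0$ put
\[ f(x,t)=F(\phi_{t+T}\pi\bar x),\qquad g(x,t)=G(\phi_{t+T}\pi\bar x)\qquad(0\le t\le\max r). \]
These functions are bounded by $1$, and their Lipschitz constants in $x$ are $O(e^T)$. Two sequences with the same future have exponentially asymptotic images under $\pi$. So $f$ and $g$ are within $O(e^{-cT})$ of the lifts of $F\circ\phi_T$ and $G\circ\phi_T$ to the suspension. Hence their correlation $\mathcal C_T(t)$ for $\hat\nu$ satisfies
\[ \mathcal C_T(t)=\mathcal C(t)+O(e^{-cT}) \]
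uniformly in $t\ge0$, and their means are within $O(e^{-cT})$ of those of $F$ and $G$.

Put $f_s(x)=\int_0^{r(x)}e^{st}f(x,t)\,dt$, and define $g_s$ likewise. Their norms $\|\cdot\|_\theta$ are $O(e^T)$ for $|\re s|\le1$. Sorting trajectories by the number $n$ of times they reach the roof, we get for $\re s>0$
\[ \int_0^\infty e^{-st}\mathcal C_T(t)\,dt=R_0(s)+\frac1{\bar r}\sum_{n\ge1}\int g_{-s}\,\cL_s^nf_s\,d\nu^+. \]
The term $R_0$ corresponds to $n=0$. It is entire, and bounded for $|\re s|\le1$. By Proposition \ref{prop:resolvent}, the Laplace transform of $\mathcal C_T-\hat\nu(f)\hat\nu(g)$ extends holomorphically to $|\re s|\le\e_0$, where it is $O(e^{2T}(1+|b|))$.

Let $\chi$ be a smooth probability density on $[0,1]$, and put $\chi_\dd(t)=\dd^{-1}\chi(t/\dd)$ for $\dd\le1$. Invert the Laplace transform of the convolution with $\chi_\dd$, and move the contour to $\re s=-\e_0$. For $t\ge1$ this gives
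\[ \mathcal C_T*\chi_\dd(t)=\hat\nu(f)\hat\nu(g)+O(\dd^{-2}e^{2T-\e_0t}). \]
Finally $\mathcal C*\chi_\dd=\mathcal C+O(\dd^\alpha)$, since $G$ is H\"older along the flow. So $\mathcal C(t)$ differs from the product of the means by $O(\dd^\alpha+e^{-cT}+\dd^{-2}e^{2T-\e_0t})$. Take $T=\e_0t/5$ and $\dd=e^{-T}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fup}}\label{ss:fup}
We may assume that $\|F\|_\infty\le1$ and that $|b|$ is large. Choose a point $y_I$ in each $I\in\cI_k$. For $J\in\cJ_\ell$ put
\begin{gather*}
F_I(x)=\frac1{\nu^-(I)}\int_Ie^{-ib(\Phi(y,x)-\Phi(y_I,x))}F(y)\,d\nu^-(y),\\
N(I,J)=\max\Big\{\sup_J|F_I|,\ \frac{\Lip_JF_I}{2C_0|b|L^{-k}}\Big\},\\
\mathcal E(k,\ell)=\sum_{I\in\cI_k,\ J\in\cJ_\ell}\nu^-(I)\,\nu^+(J)\,N(I,J)^2.
\end{gather*}
Here $\Lip_J$ is the Lipschitz constant on $J$ for $|x-x'|$. By Lemma \ref{lem:cross}(2), $N\le1$, and so $\mathcal E\le1$.

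\begin{lem}\label{lem:step}
If $L$ is large enough, there is $\kappa\in(0,1)$ with the following property. Whenever $\tau=|b|L^{-k-\ell}$ lies in $[C_0^{-2}L^{-1},C_0^{-2}]$,
\[ \mathcal E(k,\ell+1)\le(1-\lambda\kappa)\,\mathcal E(k+1,\ell). \]
\end{lem}

\begin{proof}
Fix $I\in\cI_k$ and $J\in\cJ_\ell$. Let $I_j$ be the children of $I$, with relative measures $\lambda_j\ge\lambda$. Put $N_j=N(I_j,J)$ and $M^2=\sum\lambda_jN_j^2$. It suffices to show that $N(I,J')\le M$ for every child $J'$ of $J$, and that $N(I,J')^2\le(1-\kappa)M^2$ for at least one. We may assume $M>0$, and rescale $F$ so that $M=1$.

We have
\[ F_I=\sum_j\lambda_jw_j,\qquad w_j(x)=e^{-ib(\Phi(y_{I_j},x)-\Phi(y_I,x))}F_{I_j}(x). \]
As $\sum\lambda_jN_j\le1$, we get $|F_I|\le1$ on $J$. By Lemma \ref{lem:cross}(2),
\[ \Lip_JF_I\le C_0|b|L^{-k}(1+2/L)\le\tfrac34\cdot2C_0|b|L^{-k}. \]
This gives the first assertion. For the second, with $\kappa\le7/16$, we only need a child of $J$ on which $|F_I|^2\le1-\kappa$.

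Take $y,y',x,x'$ as in Lemma \ref{lem:cross}(3). Let $I_1,I_2,J_1,J_2$ be the children containing them. Suppose that there are $x_1\in J_1$ and $x_2\in J_2$ with $|F_I(x_i)|^2>1-\kappa$ for $i=1,2$. Put $D=D(y_{I_1},y_{I_2};x_1,x_2)$. Moving the four points one at a time, Lemma \ref{lem:cross}(1) and (2) give
\[ |D-D(y,y';x,x')|\le4C_0^2L^{-k-\ell-1}. \]
So for $L$ large, $c_0\tau/2\le|bD|\le C_0^2\tau\le1$, and
\begin{equation}\label{eq:osc}
|e^{-ibD}-1|\ge c_0\tau/4.
\end{equation}

On the other hand, at each of the points $x_1,x_2$,
\[ \sum_j\lambda_j|w_j-F_I|^2+\sum_j\lambda_j(N_j^2-|w_j|^2)=1-|F_I|^2<\kappa, \]
and all terms on the left are nonnegative. Put $\varsigma=\sqrt{\kappa/\lambda}$ and assume $\varsigma\le1/10$. Then, for every $j$,
\[ |w_j(x_i)-F_I(x_i)|\le\varsigma,\qquad|w_j(x_i)|\ge1/2,\qquad N_j\le2. \]
The last bound gives $|F_{I_j}(x_1)-F_{I_j}(x_2)|\le4C_0^2\tau/L$. Now use the identity
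\[ \frac{w_1(x_1)}{w_2(x_1)}\cdot\frac{w_2(x_2)}{w_1(x_2)}=e^{-ibD}\,\frac{F_{I_1}(x_1)}{F_{I_1}(x_2)}\cdot\frac{F_{I_2}(x_2)}{F_{I_2}(x_1)}. \]
The fractions on the left are $1+O(\varsigma)$, and those on the right are $1+O(C_0^2\tau/L)$, with absolute implied constants. Hence $|e^{-ibD}-1|=O(\varsigma+C_0^2\tau/L)$. Choose first $L$ large, and then $\kappa$ so small that $\varsigma\le C_0^{-2}L^{-2}\le\tau/L$. This contradicts \eqref{eq:osc}.
\end{proof}

Fix such an $L$. Choose an integer $n$ with $|b|L^{-n}\in[C_0^{-2}L^{-1},C_0^{-2}]$, and put $k=\lfloor n/3\rfloor$, $\ell=n+1-k$. Apply Lemma \ref{lem:step} $\ell-k$ times:
\[ \mathcal E(k,\ell)\le(1-\lambda\kappa)^{\ell-k}\,\mathcal E(\ell,k)\le(1-\lambda\kappa)^{n/3}\le C|b|^{-c}. \]
The cylinders in $\cI_k$ and $\cJ_\ell$ have length at least $c\ln|b|$. So $A$ is within $C|b|^{-c}$ of a constant on each product $I\times J$, for some $c>0$. The integral in Proposition \ref{prop:fup} is therefore at most
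\[ \|A\|_\infty\sum_{I,J}\nu^-(I)\,\nu^+(J)\,N(I,J)+C|b|^{-c}\le\|A\|_\infty\,\mathcal E(k,\ell)^{1/2}+C|b|^{-c}. \]
This proves the proposition. \qed

\section{Volume growth and polygonal complexes}\label{s:appl}

\subsection{The volume of balls}
We follow the method of Margulis and Roblin, with test functions chosen so that the angular weights cancel.

\begin{proof}[Proof of Corollary \ref{cor:volume}]
We may keep $p,q$ in a compact set. Let $\chi:[0,1]\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,1]$. Put
\[ k_p(\xi,\eta)=\chi(d_p(\xi,\eta))\,d_p(\xi,\eta)^{-2h},\qquad A_p(\eta)=\int k_p(\xi,\eta)\,d\mu_p(\xi). \]
The function $A_p$ is Lipschitz. It is bounded below, since by (H) every $\eta$ is at $d_p$-distance $1$ from some point. Let $\psi\ge0$ be supported in $[-\dd,\dd]$, with integral $1$ and Lipschitz norm $O(\dd^{-2})$, where $\dd\le1$. Put $\Psi(t)=\int\psi(s)\psi(s+t)\,ds$. For $v\in\cG(\tX)$ with endpoints $\xi,\eta$, define
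\[ F(v)=\frac{\chi(d_p(\xi,\eta))}{A_p(\eta)}\,\psi(\beta_\eta(p,v(0))),\qquad G(v)=\frac{\chi(d_q(\xi,\eta))}{A_q(\xi)}\,\psi(\beta_\xi(v(0),q)). \]
These functions have uniformly bounded supports, H\"older norms $O(\dd^{-2})$, and $m$-integrals $\|\mu_p\|$ and $\|\mu_q\|$. Theorem \ref{th:mixing}, applied to their sums over $\G$, gives
\begin{equation}\label{eq:corr}
\sum_{\g\in\G}\int F(v)\,G(\g^{-1}\phi_tv)\,dm(v)=\frac{\|\mu_p\|\|\mu_q\|}{\|m\|}+O(\dd^{-4}e^{-\e t}).
\end{equation}

Fix $\g$, and put $z=\g q$ and $l=l_\g=d(p,z)$. The term of $\g$ vanishes unless $l=t+O(1)$. Let $\xi_0,\eta_0$ be the endpoints of a geodesic passing through $p$ and then through $z$. Where the integrand is not zero, $v$ passes near $p$ and later near $z$. So
\begin{equation}\label{eq:near}
d_p(\eta,\eta_0)+d_z(\xi,\xi_0)=O(e^{-l}),
\end{equation}
and also $d_p(\eta,z)+d_z(\xi,p)=O(e^{-l})$. Moreover $d_p(\xi,\eta)$ and $d_z(\xi,\eta)$ are at least $1/4$. With $s=\beta_\eta(p,v(0))$, the triangle inequality for $d_p$ and $d_z$ gives
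\begin{gather*}
\beta_\xi(v(t),z)=s+t-l+2(\xi|z)_p-2(\xi|\eta)_p=s+t-l+O(e^{-l}),\\
\frac{d\mu_p}{d\mu_z}(\eta)=e^{-hl}\,d_z(p,\eta)^{-2h}=e^{-hl}\,d_z(\xi,\eta)^{-2h}\,(1+O(e^{-l})).
\end{gather*}
By \eqref{eq:near} we may also replace $\eta$ by $\eta_0$ in $k_p/A_p$, and $\xi$ by $\xi_0$ in $k_z/A_z$, with an error $O(e^{-l})$. Conversely, \eqref{eq:near} holds wherever $k_p(\xi,\eta_0)k_z(\xi_0,\eta)\neq0$. Since
\[ \iint\frac{k_p(\xi,\eta_0)}{A_p(\eta_0)}\,\frac{k_z(\xi_0,\eta)}{A_z(\xi_0)}\,d\mu_p(\xi)\,d\mu_z(\eta)=1, \]
the term of $\g$ equals $e^{-hl}\big(\Psi(t-l)+O(\dd^{-2}e^{-l})\big)$.

Only $O(e^{ht})$ elements contribute. Taking $\e<\min(1,h)$, we conclude that $\sum_\g e^{-hl_\g}\Psi(t-l_\g)$ equals the right side of \eqref{eq:corr}. Multiply by $e^{ht}$ and integrate over $0\le t\le R$. Apart from boundedly many elements, each $\g$ with $l_\g\le R-2\dd$ contributes $1+O(\dd)$. Those with $l_\g\ge R+2\dd$ contribute nothing. The counting function is monotone, so it equals
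\[ \frac{\|\mu_p\|\|\mu_q\|}{h\|m\|}\,e^{hR}\big(1+O(\dd)+O(\dd^{-4}e^{-\e R})\big). \]
Take $\dd=e^{-\e R/5}$. The formula for the volume follows by integrating over $q$ in a fundamental domain.
\end{proof}

\subsection{Links of diameter $\pi$}
From now on $X$ is as in Theorem \ref{th:dim2}. Links carry their angular length metric. A path through a point is locally geodesic if and only if its two directions are at distance at least $\pi$ in the link \cite{BH}. By geodesic completeness, every link has diameter at least $\pi$, possibly infinite.

The ``if'' part of Theorem \ref{th:dim2} follows from Theorem \ref{th:mixing} and the next lemma. It is the hyperbolic version of an argument of Ballmann and Brin \cite{BB}.

\begin{lem}
If the link of every vertex has diameter $\pi$, then $X$ satisfies {\rm(H)}.
\end{lem}

\begin{proof}
An edge lying in no face would be an isolated point of a link. An edge lying in only one face would contradict geodesic completeness. So the link of every point is a finite graph of diameter $\pi$, without leaves and without cycles shorter than $2\pi$.

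Let $u,u'$ be at distance $\pi$ in such a link. The function $d(\cdot,u')$ is piecewise linear with slopes $\pm1$, and it is maximal at $u$. So every germ of a path at $u$ extends to a shortest path to $u'$. Two distinct germs give a cycle of length $2\pi$ through $u$ and $u'$. In particular, every shortest path of length $\pi$ lies in such a cycle. A small cone over such a cycle is a convex hyperbolic disc.

Let $c$ be a geodesic segment of $\tX$, which we also regard as a segment of $\Hy^2$. Start with a hyperbolic disc around its first point which contains an initial piece of $c$, and continue it as a thin strip along $c$. When $c$ crosses an edge or meets a vertex, the strip defines two germs at the backward direction $u$. The cycle through these germs and the forward direction $u'$ allows us to continue. After finitely many steps we have a locally isometric embedding into $\tX$ of the open $R$-neighborhood $N_R$ of $c$ in $\Hy^2$, for some $R>0$.

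By Zorn's lemma, we may assume that this map does not extend to any larger $N_{R'}$. As $N_R$ is convex and $\tX$ is CAT($-1$), it is an isometric embedding. Suppose that $R<\infty$, and extend the map to the closure. At each $z\in\partial N_R$, the inward directions form a shortest path of length $\pi$ in a link. So the map extends to a small disc around $z$. The germ of this extension is unique unless $z$ maps to a vertex or $\partial N_R$ is tangent to an edge at $z$. There are finitely many such points, because $N_R$ is bounded and strictly convex. Choose an extension at each of them. By uniqueness at the other points, the local extensions agree, and the map extends to some $N_{R'}$ with $R'>R$. Hence $R=\infty$.
\end{proof}

\subsection{Links of larger diameter}
We now prove the ``only if'' part. A geodesic which passes through a vertex with an angle greater than $\pi$ forgets its past. This gives a renewal equation, as for translation surfaces in \cite{CP}. We then use almost periodicity, as in \cite{Pol}.

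Let $p\in\tX$ be a vertex whose link has diameter greater than $\pi$. Choose nonempty open subsets $U^-,U^+$ of the link at distance greater than $\pi$ from each other. We say that a geodesic is \emph{marked} at $\g p$ if it passes through $\g p$ with backward direction in $\g U^-$ and forward direction in $\g U^+$. A neighborhood of $p$ is a cone, so any geodesic close to a marked one is also marked. Hence, for small $\dd>0$, the geodesics marked at some time in $(-\dd,\dd)$ form a nonempty open subset $\mathcal U$ of $\cG(X)$.

Let $S$ be the set of $\g\ne1$ such that the segment $[p,\g p]$ leaves $p$ through $U^+$ and reaches $\g p$ through $\g U^-$. Put $|\g|=d(p,\g p)$. Call $\g\in S$ \emph{primitive} if this segment is not marked at any interior point. Concatenations of such segments are geodesic. So $S$ is the free semigroup on the primitive elements, and $|\cdot|$ is additive on $S$.

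\begin{lem}\label{lem:gap}
The series $P(s)=\sum_{\g\ \mathrm{primitive}}e^{-s|\g|}$ has abscissa of convergence smaller than $h$.
\end{lem}

\begin{proof}
Otherwise, along a sequence $T\to\infty$, there are at least $e^{(h-o(1))T}$ primitive elements with $|\g|\in[T,T+1]$. Extend their segments to geodesics. A fixed proportion of these form a $(T,\e)$-separated subset of $\cG(X)$, for a fixed $\e>0$, and their orbits avoid $\mathcal U$ during $[1,T-1]$. As in the proof of the variational principle \cite[Theorem 8.6]{Wal}, a limit of the averages over these orbit segments is an invariant probability of entropy at least $h$. It gives no mass to the open set $\mathcal U$. But the only measure of entropy $h$ is $m/\|m\|$, which has full support.
\end{proof}

Let $a^\pm\ge0$ be nonzero Lipschitz functions with compact support in $U^\pm$, and put $\psi(t)=e^t\max(\dd-|t|,0)$. If $v\in\cG(\tX)$ is marked at $p$ at time $-s$, with directions $u^\pm$, put
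\[ F(v)=a^-(u^-)\,a^+(u^+)\,\psi(s), \]
and put $F(v)=0$ if $v$ is not marked at $p$. By the conical structure near $p$, the function $F$ is H\"older. Let $\mathcal C(t)$ be the correlation with itself of its sum over $\G$, for the measure $m$.

For $\g\in S$, write $a^+(\g)$ and $a^-(\g)$ for the values of $a^+$ and $a^-\circ\g^{-1}$ at the two ends of $[p,\g p]$. Any ray from $p$ through $U^-$ and any ray from $\g p$ through $\g U^+$ combine with this segment into a geodesic. For its endpoints, $d_p(\xi,\eta)=1$ and $d\mu_p/d\mu_{\g p}(\eta)=e^{-h|\g|}$. Therefore, for $t>2\dd$,
\[ \mathcal C(t)=c\sum_{\g\in S}a^+(\g)\,a^-(\g)\,e^{-h|\g|}\,\Psi(t-|\g|), \]
where $\Psi(t)=\int\psi(s)\psi(s+t)\,ds$ and $c=\int a^-d\mu_p\int a^+d\mu_p>0$. In these last two integrals, a boundary point is identified with its direction at $p$.

Let $P_+$, $P_-$ and $P_{+-}$ be the series $P$ with the weights $a^+$, $a^-$ and $a^+a^-$ inserted. By unique factorization in $S$, the Laplace transform of $\mathcal C$ is, for $\re s>0$ and up to an entire function,
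\[ c\,\widehat\Psi(s)\,Z(h+s),\qquad Z=P_{+-}+\frac{P_+P_-}{1-P}. \]
The two-sided transform $\widehat\psi(s)=4\sinh^2(\dd(s-1)/2)/(s-1)^2$ vanishes only on the line $\re s=1$. So $\widehat\Psi(s)=\widehat\psi(s)\widehat\psi(-s)$ has no zero in $|\re s|<1$.

Suppose that $m/\|m\|$ is exponentially mixing. Then $\mathcal C(t)$ converges exponentially fast to a positive limit. So, for some $\e>0$, the function $Z$ has a pole at $h$ and no other pole in the strip $|\re s-h|<\e$. By Lemma \ref{lem:gap}, we may assume that the four series converge absolutely in this strip. The pole at $h$ forces $P(h)=1$. It also forces $P_+(h)P_-(h)>0$, since these series have nonnegative coefficients.

By Dirichlet's theorem on simultaneous approximation, there are $b_k\to\infty$ with $e^{ib_k|\g|}\to1$ for every $\g\in S$. Then $P(s+ib_k)\to P(s)$ uniformly near $h$, and the same holds for $P_\pm$. By Hurwitz's theorem, $1-P$ has zeros $s_k$ with $s_k-ib_k\to h$. For $k$ large, $P_+(s_k)P_-(s_k)\ne0$. So $s_k$ is a pole of $Z$ in the strip, different from $h$. This contradiction completes the proof of Theorem \ref{th:dim2}. \qed

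\end{document}
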